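\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Hn}[1]{\|#1\|_{H^{1/2}}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\title{Mesoscopic eigenvalue statistics of Wigner matrices\\ at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
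We prove the mesoscopic central limit theorem in the bulk of a real symmetric Wigner matrix for every test function in $H^{1/2}$ and on every scale $\eta$ with $\eta\to0$ and $N\eta\to\infty$. The entries need $4+\eps$ moments and a law that dominates a multiple of Lebesgue measure on some interval. For discrete entries the statement is false, and we prove it for a smaller class of functions.
\end{abstract}

\section{Introduction}

Consider an $N\times N$ real symmetric Wigner matrix $H$ whose limiting eigenvalue density is $\varrho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. Given an energy $E\in(-2,2)$, a scale $\eta$ and a function $f$, put $f_\eta(x)=f((x-E)/\eta)$. When $N^{-1}\ll\eta\ll1$, the fluctuations of $\tr f_\eta(H)$ are expected to be Gaussian with variance
\begin{equation}\label{sigma}
\sigma(f)^2=\frac1{2\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2\dd x\,\dd y=\frac1\pi\int|\xi|\,|\hat f(\xi)|^2\,\dd\xi ,
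\end{equation}
where $\hat f$ is the unitary Fourier transform. For $f\in L^2$ this is finite exactly when $f$ belongs to the Sobolev space $H^{1/2}$.

After work of Boutet de Monvel and Khorunzhy \cite{BK} and of Lodhia and Simm \cite{LoS}, He and Knowles \cite{HK} proved the Gaussian limit for $\eta=N^{-a}$ with any fixed $a\in(0,1)$. They assume $4+\eps$ moments, and that $f$ has a H\"older continuous derivative and decays at infinity. Their theorem has since been extended to other observables and ensembles; see \cite{LS1,CES,EL} and the references there. These extensions also concern differentiable test functions.

The regularity of $f$ has mostly been studied on the macroscopic scale $\eta=1$. Johansson \cite[Remark 2.5]{Jo} conjectured that finiteness of the limiting variance suffices. This is known for Haar unitary matrices \cite{DE} and for the GUE \cite{Ko}. Sosoe and Wong \cite{SW} reached $H^{1+\eps}$ for general Wigner matrices. The closest result to ours is that of Landon and Sosoe \cite{LS}. For entries with a smooth subgaussian density, and $g$ supported in the bulk, they prove that the variance of $\tr g(H)$ is at most $C_\eps\|g\|_{H^{1/2+\eps}}^2$. The same exponent appears in Zhang's recent work on Gaussian $\beta$-ensembles \cite{Zh}. To our knowledge the endpoint $H^{1/2}$ was open even for the GOE.

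In this paper we reach the endpoint, in the bulk, for both the variance bound and the central limit theorem. We replace smoothness of the entries by a lower bound for their law on one interval, and we allow every scale with $\eta\to0$ and $N\eta\to\infty$. We also show that some assumption on the law is necessary, and we treat arbitrary laws for a class of functions strictly larger than that of \cite{HK}. We do not treat the spectral edges or complex Hermitian matrices.

The proof has three steps. Suppose first that $H$ has a Gaussian component, which we reveal along a matrix Brownian motion $B_u$. This writes $\tr g(H)$ as a martingale. Its bracket is governed by the matrices $T_ug(W)=\E\,g'(W+B_u)$, which involve only one-point functions. (A related use of a semigroup gradient appears in \cite{Zh}.) The main estimate is
\begin{equation}\label{keyintro}
N^{-1}\E\|T_ug(W)\|_{\HS}^2\le C\min\big\{u^{-2}\|g\|_2^2,\ \|g'\|_2^2\big\},
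\end{equation}
with no factor $N^\eps$, for all small $u>0$. Splitting $g$ at frequency $1/u$ and integrating over $u$ gives exactly the $H^{1/2}$ norm. For $u\ge1/N$ and typical $W$, we obtain \eqref{keyintro} from a three-dimensional integral formula (Section \ref{sec:formula}). For small $u$ and atypical $W$ we integrate by parts along vector fields that translate the eigenvalues in a microscopic window (Section \ref{sec:ibp}). The two estimates are combined in Section \ref{sec:gauss}.

The second step removes the Gaussian component for frequencies up to $N^{1+c}$. It uses a Lindeberg comparison in which the error is a small multiple of the quantity being estimated. The third step treats higher frequencies. If the law of the entries is bounded below on an interval, then a random positive fraction of them has a Gaussian component. We show that these entries alone suffice to translate the eigenvalues in a microscopic window. Both steps are completed in Section \ref{sec:relax}.

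\subsection*{Conventions}
Constants $C,c>0$ do not depend on $N$, and $N$ is large. We fix $\kappa>0$, put $I=[-2+\kappa,2-\kappa]$, and call a real function supported in $I$ a \emph{bulk function}. Constants may depend on $\kappa$. Since $\kappa$ is arbitrary, we enlarge $I$ slightly when needed. An event has \emph{very high probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $\xi\prec\zeta$ if $|\xi|\le N^\eps\zeta$ with very high probability for every $\eps>0$.

\section{Results}

\begin{definition}
A \emph{Wigner matrix} is a real symmetric matrix $H$ whose upper-triangular entries are independent and centred, with $\E H_{ij}^2=1/N$ for $i\ne j$ and $\E|\sqrt NH_{ij}|^{4+\eps_0-2\delta_{ij}}\le C$ for some fixed $\eps_0\in(0,1]$. It is \emph{light-tailed} if each moment of $\sqrt NH_{ij}$ is bounded uniformly in $N,i,j$. It satisfies the \emph{Doeblin condition} if there is $c>0$ such that, for all $N$ and $i<j$, the law of $\sqrt NH_{ij}$ dominates $c$ times Lebesgue measure on some interval of length $c$.
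\end{definition}

For identically distributed entries, the Doeblin condition holds as soon as the law has an absolutely continuous part whose density is positive and continuous at one point. Atoms are allowed. We write
\[
X_H(g)=\tr g(H)-N\int g\varrho,\qquad \Hn g^2=\|g\|_2^2+\sigma(g)^2 .
\]
Throughout, $E\in(-2,2)$ is fixed, $\chi\in C_c^\infty(-2,2)$ equals $1$ near $E$, and $\eta=\eta_N$ is any sequence with $\eta\to0$ and $N\eta\to\infty$.

\begin{theorem}[Critical regularity]\label{thm:main}
Let $H$ be a Wigner matrix satisfying the Doeblin condition. Then for every real Borel function $f\in H^{1/2}(\R)$,
\begin{equation}\label{clt}
X_H(\chi f_\eta)\overset d\longrightarrow\mathcal N\big(0,\sigma(f)^2\big).
\end{equation}
\end{theorem}

By linearity, joint convergence holds for finitely many test functions. The cutoff $\chi$ only keeps the tails of $f_\eta$ away from the edges. If $f$ has compact support, then $\chi f_\eta=f_\eta$ for large $N$.

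\begin{theorem}[Variance bound]\label{thm:var}
Let $H$ be a light-tailed Wigner matrix satisfying the Doeblin condition, and suppose that the variables $\sqrt NH_{ii}$ have uniformly bounded densities. Then for every bulk function $g\in H^{1/2}$,
\[
\E X_H(g)^2\le C\Hn g^2 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:var} covers the matrices of \cite{LS}. Suppose in addition that the diagonal and the off-diagonal entries of $\sqrt NH$ each have a fixed law. Then $X_H(g)$ has a Gaussian limit for smooth bulk $g$ (see Lemma \ref{lem:smooth}), and by density the same holds for every bulk $g\in H^{1/2}$. This is the bulk case of Johansson's conjecture for these matrices.
\end{remark}

Next we drop the Doeblin condition. Put $\osc_hf(x)=\sup_{|t|\le h}|f(x+t)-f(x)|$.

\begin{theorem}[Arbitrary entries]\label{thm:general}
There is $\alpha_0=\alpha_0(\eps_0)<1$ such that \eqref{clt} holds for every Wigner matrix and every continuous $f\in H^{1/2}(\R)$ satisfying
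\begin{equation}\label{osc}
\int\osc_hf(x)\,\dd x=O(h^\alpha)\quad(0<h\le1)
\end{equation}
for some $\alpha\in(\alpha_0,1]$. For light-tailed matrices one can take $\alpha_0=2/3$.
\end{theorem}

Condition \eqref{osc} holds with $\alpha=1$ for functions of bounded variation, in particular for the test functions of \cite{HK}. It also holds for compactly supported functions in $C^\alpha$ or $H^\alpha$ when $\alpha>1/2$. Some extra condition on $f$ is unavoidable.

\begin{proposition}[Discrete entries]\label{prop:counter}
Let $H$ be a Wigner matrix whose entries take finitely many values. There is a continuous, compactly supported $f\in H^{1/2}$ such that $\tr f_\eta(H)-c_N$ is not tight for any choice of constants $c_N$.
\end{proposition}

We do not know whether the exponent $2/3$ can be lowered to $1/2$.

\section{Tools}

Let $G(z)=(H-z)^{-1}$ and $m_H=N^{-1}\tr G$, and let $m$ be the Stieltjes transform of $\varrho$. We write $\lambda_1\le\dots\le\lambda_N$ for eigenvalues and $\gamma_i$ for the $N$-quantiles of $\varrho$. Put
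\[
\nu_x=\im m_H(x+\ii/N)=\sum_i\frac1{1+N^2(\lambda_i-x)^2},\qquad \Gamma(z)=1\vee\max_{i,j}|G_{ij}(z)| .
\]
By the Ward identity, $|(G^2)_{ij}|\le\Gamma/|\im z|$, so $y\,\Gamma(x+\ii y)$ is nondecreasing in $y>0$. Let $B_u$ be the symmetric matrix Brownian motion with $\E(B_u)_{ij}^2=u(1+\delta_{ij})/N$. Thus $B_1$ is the GOE.

\subsection{Known results}
We use the following facts.
\begin{itemize}
\item[(T1)] \cite{EYY,BEKYY} For a light-tailed Wigner matrix, $\sum_i|\lambda_i-\gamma_i|\prec1$. Uniformly for bounded $z$ with $\im z\ge N^{-1/2}$ and deterministic unit vectors $x,y$,
\[
m_H(z)-m(z)\prec(N\im z)^{-1},\qquad\langle x,(G(z)-m(z))y\rangle\prec(N\im z)^{-1/2}.
\]
\item[(T2)] \cite[Theorem 2.8]{EKYY} (see \cite[Section 2]{HK2} for general diagonal variances). Suppose a Wigner matrix satisfies $\E|H_{ij}|^k\le C_kN^{-1-\eps(k-2)}$ for all $k\ge2$ and some $\eps>0$. Then $\Gamma(z)\prec1+(N\im z)^{-1}$ simultaneously for $\re z\in I$ and $0<\im z\le2$. (Small $\im z$ is covered by the monotonicity above.) In particular $\nu_x\prec1$ for $x\in I$, and unit eigenvectors with eigenvalue in $I$ have entries $\prec N^{-1/2}$.
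\item[(T3)] \cite{FFG,Sh} The mean eigenvalue density of the GOE is $\varrho+O(N^{-1})$ uniformly on $I$. Hence $|\E X_{B_1}(g)|\le C\|g\|_1$ for bulk $g$.
\item[(T4)] Meyer's inequality \cite[Section 1.5]{Nu}. For smooth functions of a standard Gaussian vector put $\|F\|_{j,q}=\sum_{i\le j}(\E\|\nabla^iF\|_{\HS}^q)^{1/q}$. Let $\nabla^*$ be the adjoint of $\nabla$ for the Gaussian measure. Then $\|\nabla^*U\|_{j,q}\le C_{j,q}\|U\|_{j+1,q}$ for $1<q<\infty$, with a constant independent of the dimension.
\item[(T5)] Spectral averaging: $\int g(H)_{ii}\,\dd H_{ii}=\int g$. Hence $\E\tr|g|(H)\le NK\|g\|_1$ if each $H_{ii}$ is independent of the other entries and has density at most $K$.
\end{itemize}

We say that $g\in C_c^\infty$ has \emph{size $A$ at scale $\ell$} if $\|g^{(j)}\|_1\le C_jA\ell^{1-j}$ for all $j\ge0$. Let $\tilde g$ be the almost analytic extension $\sum_{j\le n}(\ii y)^jg^{(j)}(x)/j!$, cut off smoothly at $|y|\asymp\ell$. The Helffer--Sj\"ostrand formula then reads
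\begin{equation}\label{HS}
g(H)=\frac1\pi\int\bar\partial\tilde g(z)\,G(z)\,\dd^2z,\qquad\int|\bar\partial\tilde g(x+\ii y)|\,\dd x\le C_nA\,(|y|/\ell)^n\,\mathbf 1_{|y|\le2\ell}.
\end{equation}
Finally, $\theta\in C_c^\infty(-1,1)$ has integral $1$ and vanishing moments of orders $1,\dots,k$, for a large fixed $k$. We write $\theta_\ell=\ell^{-1}\theta(\cdot/\ell)$.

\subsection{A local law down to the eigenvalue spacing}
Let $\rho_0=\min_I\im m(x+\ii0)\in(0,1]$. For $x\in I$ and $u>0$ define the cone
\[
\mathcal D(x,u)=\{w:60\im w\ge\rho_0(u+|\re w-x|)\}.
\]
A matrix $W$ is \emph{$\delta$-regular at $(x,u)$} if $|m_W-m|\le\delta$ on $\mathcal D(x,u)$. The next lemma is proved by the bootstrap of \cite{CMS}.

\begin{lemma}\label{lem:local}
Let $H=aW+V$, where $W$ is a light-tailed Wigner matrix, $a=1+o(1)$, and $V$ is deterministic of bounded rank. Fix $\delta,D,K>0$ and let $1/N\le u\le1$.
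\begin{itemize}
\item[(i)] If $J\subset I$ is an interval of length at most $Ku$, then with probability at least $1-C(Nu)^{-D}$ the matrix $H$ is $\delta$-regular at $(x,u)$ for all $x\in J$.
\item[(ii)] Every moment of $\im m_H(x+\ii u)$ is bounded uniformly in $x\in I$ and $u$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that for $z=x+\ii y$ with $x\in I$ and $0<y\le1$,
\begin{equation}\label{weak}
\P(|m_H(z)-m(z)|>\delta)\le C(Ny)^{-D}.
\end{equation}
We may assume that $\delta$ is small and $Ny$ is large. Since $V$ changes $m_H$ by $O(1/(Ny))$, rescaling reduces us to $H=W$. By (T1) we may assume $y<N^{-1/2}$.

Put $y_k=2^ky$ and $z_k=x+\ii y_k$, and let $n$ be minimal with $y_n\ge N^{-1/2}$. Let $\mathcal A_k$ be the event that $|m_H-m|\le\delta$ at $z_k,\dots,z_n$. On $\mathcal A_{k+1}$ we have $c\le\im m_H(z_l)\le C$ for $k\le l\le n$, because doubling $y$ changes $\im m_H$ by a factor of at most $2$. Schur's formula gives
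\[
-1/G_{ii}=z+m_H+Z_i,\qquad Z_i=-H_{ii}+h^{T}G^{(i)}h-m_H ,
\]
where $h$ is the $i$th column without its diagonal entry and $G^{(i)}$ is the resolvent of the minor. We have $|\tr G-\tr G^{(i)}|\le1/y$ and $\|G^{(i)}\|_{\HS}^2=\im\tr G^{(i)}/y$. The usual moment bound for quadratic forms therefore yields
\[
\|Z_i(z_l)\mathbf 1_{\mathcal A_{k+1}}\|_q\le C_q(Ny_l)^{-1/2}\qquad(k\le l\le n)
\]
for every $q$. Hence $\P(\mathcal A_{k+1},\,|G_{ii}(z_l)|>2/c)\le C_D(Ny_l)^{-D}$ for every $D$. Since $|G_{ii}(z_k)|\le2^{l-k}|G_{ii}(z_l)|$ and $|G_{ii}(z_k)|\le N$, it follows that $\|G_{ii}(z_k)\mathbf 1_{\mathcal A_{k+1}}\|_q\le C_q$. Now
\[
(m_H-m)(m_H-1/m)=1+zm_H+m_H^2=-N^{-1}\sum_iZ_iG_{ii},
\]
and $|m_H-1/m|\ge\im m\ge c$. Markov's inequality gives $\P(\mathcal A_{k+1}\setminus\mathcal A_k)\le C(Ny_k)^{-D}$. Summing over $k$ and using (T1) for $\mathcal A_n$ proves \eqref{weak}.

For (i), the bound $|m_H'(w)|\le\im m_H(w)/\im w$ shows that it suffices to check $|m_H-m|\le\delta/2$ at a bounded number of points at each dyadic height. We use \eqref{weak} below height $N^{-1/2}$ and (T1) above it. Heights larger than $4/\delta$ are trivial. For (ii), combine \eqref{weak} with $\im m_H(x+\ii u)\le t\im m_H(x+\ii tu)$ for $t\ge1$.
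\end{proof}

\subsection{Smooth test functions}
The following calculation is classical \cite{KKP,LP,HK,LS1}. We include it because we need a polynomial error term for entries that are not identically distributed.

\begin{lemma}\label{lem:smooth}
There is an absolute constant $c_*\in(0,1)$ with the following property. Let $H$ be a light-tailed Wigner matrix and $g$ a bulk function with $\|g^{(j)}\|_1\le C_jN^{jc_*}$ for all $j\ge0$. Put $X=X_H(g)$. There are real numbers $\mu=O(\|g\|_1)$ and $\varsigma=\sigma(g)^2+O(\|g\|_1^2)$ such that
\[
\E X\Psi(X)=\mu\,\E\Psi(X)+\varsigma\,\E\Psi'(X)+O(N^{-1/4})
\]
for $\Psi(x)=x$, and for $\Psi(x)=e^{\ii tx}$ uniformly in bounded $t$.
\end{lemma}

\begin{proof}
Apply \eqref{HS} with $\ell=N^{-c_*}$ and $n$ large. The region $|\im z|\le\ell^2$ is negligible, so let $|\im z|\ge\ell^2$. Write $O_*(a)$ for a term that is $\prec N^{Cc_*}a$ with $C$ absolute. Let $\partial$ be the derivative in $H_{ij}=H_{ji}$. All derivatives of $G_{ij}$ and $X$ of order one to four are deterministically $O(N^{Cc_*})$. By (T1), $X=O_*(1)$, and for $i\ne j$,
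\[
\partial X=2g'(H)_{ij}=O_*(N^{-1/2}),\qquad\partial^2X=\beta+O_*(N^{-1/2}),\qquad\beta=\frac2\pi\int g\im(m^2)'.
\]
Here we used $\partial^2\tr G=2\partial_z(G_{ii}G_{jj}+G_{ij}^2)$. For $i=j$ we have $\partial X=\int g'\varrho+O_*(N^{-1/2})$.

Write $\Psi=\Psi(X)$, and let $\mathcal C_k$ denote cumulants. The cumulant expansion gives
\[
\E(N+z\tr G)\Psi=\sum_{i,j}\E H_{ij}G_{ij}\Psi=\sum_{k=1}^3\sum_{i,j}\frac{\mathcal C_{k+1}(H_{ij})}{k!}\E\partial^k(G_{ij}\Psi)+O_*(N^{-1/2}).
\]
Put $\zeta=\sum_i(\E H_{ii}^2-2/N)$ and $\xi=\sum_{i\ne j}\mathcal C_4(H_{ij})$, which are both bounded. Up to $O_*(N^{-1/2})$, the term $k=1$ is the expectation of
\[
-\tfrac1N\big((\tr G)^2+\tr G^2\big)\Psi+\tfrac2N\tr(Gg'(H))\Psi'+\zeta\Big(-m^2\Psi+m\Psi'\int g'\varrho\Big).
\]
For $k=2$ and $i\neq j$ we have
\[
\partial^2(G_{ij}\Psi)=G_{ij}(6m^2\Psi+\beta\Psi')-4m^2g'(H)_{ij}\Psi'+O_*(N^{-1}).
\]
The isotropic bound in (T1) gives $\sum_{j\ne i}\mathcal C_3(H_{ij})G_{ij}=O_*(N^{-3/2})$, and likewise for $g'(H)$. So the term $k=2$ is $O_*(N^{-1/2})$. For $k=3$ and $i\ne j$ we have $\partial^3(G_{ij}\Psi)=-6m^4\Psi-3m^2\beta\Psi'+O_*(N^{-1/2})$. The terms with $i=j$ and $k\ge2$ are negligible. Using $1+zm+m^2=0$, we obtain
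\begin{multline*}
(z+2m)\,\E(\tr G-Nm)\Psi=-(m'+\zeta m^2+\xi m^4)\,\E\Psi\\
+\Big(2\int\frac{g'(y)\varrho(y)}{y-z}\dd y+\zeta m\int g'\varrho-\frac\xi2m^2\beta\Big)\E\Psi'+O_*(N^{-1/2}).
\end{multline*}
Divide by $z+2m$, whose boundary value on $I$ is $2\pi\ii\varrho$, and integrate against $\bar\partial\tilde g/\pi$. By Stokes' theorem a coefficient $A(z)$ becomes $\frac1\pi\int g\im A(x+\ii0)\,\dd x$. This gives $\mu=O(\|g\|_1)$ and
\[
\varsigma=\frac1{\pi^2}\int\frac{g(x)}{\varrho(x)}\,\mathrm{p.v.}\!\!\int\frac{g'(y)\varrho(y)}{x-y}\,\dd y\,\dd x+O(\|g\|_1^2).
\]
Replacing $\varrho(y)$ by $\varrho(x)$ turns the double integral into $\sigma(g)^2$. The error has a smooth kernel, so it is $O(\|g\|_1^2)$ after an integration by parts in $y$.
\end{proof}

\section{The spectral measure of a deformed GOE}\label{sec:formula}

In this section $W=\operatorname{diag}(\lambda_1,\dots,\lambda_N)$ is deterministic and $s=u/N$. Put $R_i(z)=\E(W+B_u-z)^{-1}_{ii}$ for $\im z>0$. We shall see that $R_i$ extends to an entire function. The averaged spectral measure of $W+B_u$ at the $i$th basis vector thus has the density $p_i=\pi^{-1}\im R_i$.

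\begin{proposition}\label{prop:dos}
There is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$, $1/N\le u\le\delta_0$ and $x\in I$. If $W$ is $\delta$-regular at $(x,u)$, then for all $i$,
\begin{align}
|p_i'(x)|&\le\frac C{(\lambda_i-x)^2+u^2},\label{lip}\\
\Big|p_i(x)-\frac1\pi\im\frac1{\lambda_i-x-um(x)}\Big|&\le\frac{Cu\,(\delta+u+(Nu)^{-1/2})}{(\lambda_i-x)^2+u^2}.\label{poisson}
\end{align}
\end{proposition}

\subsection{An integral formula}
The formula below is of the kind produced by the supersymmetric method. See \cite{DPS}, and \cite{Sh} for the undeformed GOE. For $w\in\mathbb C$ and $w_1,w_2$ in the upper half-plane, put
\begin{gather*}
a_k=\frac s{(\lambda_k-w)(\lambda_k-w_1)},\qquad b_k=\frac s{(\lambda_k-w)(\lambda_k-w_2)},\\
J=1-\sum_ka_k-\sum_kb_k+\sum_{k\ne l}a_kb_l .
\end{gather*}
Let $J_i$ be $J$ with the index $i$ omitted from all sums. Let
\[
\phi(w)=\sum_k\log(\lambda_k-w)+\frac{(w-z)^2}{2s},
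\]
with a holomorphic branch in the upper half-plane. The function $e^{\phi}$ is entire. Fix any $\omega$ with $\im\omega>0$. Let $w$ run over the vertical line through $\omega$, and let $w_1,w_2$ run over $\{\omega+t+\ii|t|/2:t\in\R\}$ with $\re w_1<\re w_2$.

\begin{lemma}\label{lem:formula}
There is an absolute constant $c_1\in\mathbb C$ such that the measure
\[
\dd\mu_z=c_1s^{-2}(w_2-w_1)\,e^{\phi(w)-\phi(w_1)/2-\phi(w_2)/2}\,\dd w\,\dd w_1\,\dd w_2
\]
satisfies
\[
\int J\,\dd\mu_z=1,\qquad\int\frac{J_i}{\lambda_i-w}\,\dd\mu_z=R_i(z)
\]
for $\im z>0$. Both integrals are entire functions of $z$.
\end{lemma}

\begin{proof}
For $D=\operatorname{diag}(d_k)$ consider $F=\E[\det(D+B_u)/\det(W+B_u-z)]$. At $D=W-z$ we have $F=1$ and $\partial F/\partial d_i=R_i(z)$. Write
\[
\det(W+B_u-z)^{-1}=\Big(\frac\ii{2\pi}\Big)^N\int_{\R^{N\times2}}e^{-\frac\ii2\tr Z^T(W+B_u-z)Z}\,\dd Z .
\]
For a complex symmetric matrix $A$ we have $\E\det(A+B_u)=\E\det(A+\ii\sqrt s\,\xi)$, where $\xi$ is a standard normal variable. Indeed, both sides are orthogonally invariant polynomials in $A$. For diagonal $A$ both equal $\sum_k(-s)^k(2k-1)!!\,e_{N-2k}(A)$, where $e_j$ is the $j$th elementary symmetric polynomial. With $\tilde D=D+\ii\sqrt s\,\xi$, a Gaussian shift now gives
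\begin{align*}
\E\big[\det(D+B_u)e^{-\frac\ii2\tr Z^TB_uZ}\big]&=e^{-\frac s4\tr(Z^TZ)^2}\,\E\det(\tilde D-\ii sZZ^T)\\
&=\E\big[e^{\frac\ii2\tr QZ^TZ}\det\tilde D\,\det(1_2-\ii sZ^T\tilde D^{-1}Z)\big].
\end{align*}
Here $Q$ is an independent $2\times2$ GOE matrix with $\E Q_{ab}^2=s(1+\delta_{ab})$. Its eigenvalues $q_1<q_2$ have density proportional to $s^{-3/2}(q_2-q_1)e^{-(q_1^2+q_2^2)/4s}$.

Diagonalize $Q$ by a rotation of the columns of $Z$, and put $w_a=z+q_a$. The integral over $Z$ is Gaussian. It has total mass $\prod_{k,a}(\lambda_k-w_a)^{-1/2}$, and the variables $Z_{ka}$ are independent with variances $-\ii/(\lambda_k-w_a)$. By Wick's rule, the $2\times2$ determinant averages to $J$, with $\lambda_k-w$ replaced by $\tilde d_k$. The product $J\prod_k\tilde d_k$ is affine in each $d_i$, with derivative $J_i\prod_{k\ne i}\tilde d_k$. Setting $D=W-z$ and $w=z-\ii\sqrt s\,\xi$, we obtain both formulas on the contours $w\in z+\ii\R$ and $w_a\in z+\R$.

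The integrands are entire in $w$ and holomorphic in $w_1,w_2$ in the upper half-plane. They have Gaussian decay between the old and the new contours. Cauchy's theorem, applied to the iterated integral, therefore moves the contours as claimed. On the new contours $z$ enters only through the Gaussian factors, so the integrals are entire in $z$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dos}}
\emph{Step 1: the saddle point.} Take $z=x$. For small $\delta_0$ the map $w\mapsto x+um_W(w)$ sends the disc $|w-x-um(x)|\le\rho_0u/2$ into itself. It therefore has a fixed point $\omega$, the subordination point of \cite{Bi}. Writing $v=\im\omega$, we have
\begin{equation}\label{omega}
|\omega-x-um(x)|\le(\delta+Cu)u,\qquad\rho_0u/2\le v\le2u,\qquad\sqrt s\le Cv .
\end{equation}
Consider the convex cone $\mathcal C=\{w:\im w\ge v/4+|\re(w-\omega)|/2\}$. For $w\in\mathcal C$, the disc of radius $\im w/2$ about $w$ lies in $\mathcal D(x,u)$. By Cauchy's estimate, $|m_W|\le2$ and $u|m_W'|\le1/10$ on $\mathcal C$ if $\delta_0$ is small. Since $s\phi'(w)=w-x-um_W(w)$, it follows that on $\mathcal C$,
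\begin{equation}\label{quad}
|s\phi'(w)|\le2|w-\omega|,\qquad\Big|\phi(w)-\phi(\omega)-\frac{(w-\omega)^2}{2s}\Big|\le\frac{|w-\omega|^2}{20s}.
\end{equation}
We use the contours through this $\omega$. Then $\re(\phi(w_a)-\phi(\omega))\ge|w_a-\omega|^2/4s$. As $\re\phi(\bar w)=\re\phi(w)$, on the vertical line we have
\begin{equation}\label{vert}
\re(\phi(w)-\phi(\omega))\le-\frac9{20s}(|\im w|-v)^2\qquad\text{if }|\im w|\ge v/4 .
\end{equation}

Subtract the two identities of Lemma \ref{lem:formula}, and differentiate in $z$ with $\omega$ fixed. This gives
\begin{equation}\label{RK}
R_i(x)-\frac1{\lambda_i-\omega}=\int K\,\dd\mu_x,\qquad R_i'(x)=\int KY\,\dd\mu_x,
\end{equation}
where
\[
K=\frac{(w-\omega)J_i}{(\lambda_i-w)(\lambda_i-\omega)}+\frac{J_i-J}{\lambda_i-\omega},\qquad Y=\frac1s\Big(\frac{w_1+w_2}2-w\Big).
\]
Put $\Lambda=|\lambda_i-\omega|\asymp|\lambda_i-x|+u$. By \eqref{omega}, it suffices to bound the two integrals in \eqref{RK} by $C\sqrt s\Lambda^{-2}$ and $C\Lambda^{-2}$, respectively.

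\emph{Step 2: the region $|\im w|\ge v/4$.} Put $w'=\re w+\ii|\im w|$ and $r=|w'-\omega|+|w_1-\omega|+|w_2-\omega|$. By \eqref{quad} and \eqref{vert}, the density of $|\mu_x|$ is at most $Cs^{-2}re^{-cr^2/s}$. Hence $\int r^n\,\dd|\mu_x|\le C_ns^{n/2}$ over this region.

For $\zeta\in\mathcal C$ we have $|\lambda_i-\zeta|\ge c\Lambda$ and $\sum_ks|\lambda_k-\zeta|^{-2}=u\im m_W(\zeta)/\im\zeta\le C$. Therefore
\begin{equation}\label{ab}
\sum_k(|a_k|+|b_k|)\le C,\qquad\sum_k|a_kb_k|\le\frac{Cs}{v^2},\qquad|a_i|+|b_i|+|J_i-J|\le\frac{Cs}{\Lambda^2}.
\end{equation}
If $\im w>0$, then $|K|\le C(r+\sqrt s)\Lambda^{-2}$ and $|Y|\le r/s$, which gives the required bounds.

If $\im w<0$, then $Y$ is larger, but $J_i$ is small. Indeed, $|w-w_1|\ge v$, so \eqref{quad} gives
\[
\Big|1-\sum_ka_k\Big|=\Big|\frac{s\phi'(w)-s\phi'(w_1)}{w-w_1}\Big|\le\frac{Cr}v .
\]
The same holds for $b_k$. With \eqref{ab} we get $|J_i|\le C(r^2+s)/v^2$. Thus
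\[
|K|\le\frac{C(r^2+s)(r+v)}{v^2\Lambda^2},\qquad|Y|\le\frac{C(r+v)}s .
\]
Since $\sqrt s\le Cv$, this again gives the required bounds.

\emph{Step 3: the region $|\im w|\le v/4$.} Put $w_*=\re\omega+\ii v/4$, so that $|\lambda_k-w|\le|\lambda_k-w_*|$ for all $k$. Each monomial of $K$ contains each factor $(\lambda_k-w)^{-1}$ at most once, because $J_i$ omits the index $i$. We can therefore bound $K\prod_k(\lambda_k-w)$ term by term, using \eqref{ab} at $w_*$. Passing from $w_*$ to $w$ increases the Gaussian factor in $e^\phi$ by at most $e^{v^2/32s}$. Since $\frac9{20}\cdot\frac9{16}-\frac1{32}>\frac15$, \eqref{vert} at $w_*$ gives
\[
|Ke^{\phi(w)-\phi(\omega)}|\le Cv\Lambda^{-2}e^{-v^2/5s}.
\]
Also $|Y|\le C(v+|w_1-\omega|+|w_2-\omega|)/s$. This region thus contributes at most
\[
C\sqrt s\,\Lambda^{-2}(v^2/s)e^{-v^2/5s}\qquad\text{and}\qquad C\Lambda^{-2}(v^2/s)^{3/2}e^{-v^2/5s}
\]
to the two integrals. This completes the proof. \qed

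\section{Integration by parts on the microscopic scale}\label{sec:ibp}

In this section $H=A+\Theta\circ B_u$, where $0<u\le1/N$ and $\circ$ is the entrywise product. The pair $(A,\Theta)$ is independent of $B_u$, and $\E'$ denotes expectation over $B_u$. We consider two cases.
\begin{itemize}
\item The \emph{full case}: all $\Theta_{ij}=1$. We then put $p=1$.
\item The \emph{masked case}: $\Theta$ is symmetric with zero diagonal, and its entries above the diagonal are independent Bernoulli variables with fixed mean $p>0$. We then also assume that $H$ satisfies the conclusions of (T2).
\end{itemize}
Put $s=u/N$. For $x_\alpha=\alpha/N\in I$, let $I_\alpha$ and $I_\alpha^+$ be the intervals about $x_\alpha$ of radii $1/N$ and $2/N$, and put $\nu_\alpha=\nu_{x_\alpha}$. A smooth partition of unity writes any bulk function as $g=\sum_\alpha g_\alpha$, with $g_\alpha$ supported in $I_\alpha$. Any smooth $h$ supported in $I_\alpha$ can be written as
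\begin{equation}\label{prim}
h=h_1'+h_0,\qquad\|h_1\|_\infty\le\|h\|_1,\qquad\|h_0\|_\infty\le CN\|h\|_1,
\end{equation}
with $h_0,h_1$ smooth and supported in $I_\alpha^+$. To see this, let $h_1$ be a cut-off primitive of $h$.

\begin{lemma}\label{lem:ibp}
For each $\alpha$ there are random variables $S_0\in[0,1],S_1,S_2,\dots$ such that
\begin{equation}\label{ibp}
\E'[S_0\tr g^{(k)}(H)]=\E'[S_k\tr g(H)]
\end{equation}
for all smooth $g$ supported in $I_\alpha^+$. They satisfy $\|S_k\|_q\le Cs^{-k/2}\|1+\nu_\alpha\|_C^C$ with $C=C(k,q)$. In the full case $S_0=1$, and \eqref{ibp} holds without the traces. In the masked case $S_0=1$ with very high probability.
\end{lemma}

\begin{proof}
Let $\psi$ be a bump function of size $1$ at scale $1/N$. We take it equal to $1$ on $I_\alpha^+$ and supported within distance $3/N$ of $x_\alpha$. Put $Q=\psi(H)$ and $M_{ij}=\Theta_{ij}/p-1$. Define an operator on symmetric matrices by
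\[
\mathcal LZ=Q\big(M\circ(QZQ)\big)Q .
\]
Let $\rho,\tilde\rho$ be smooth $[0,1]$-valued functions supported in $(-\frac14,\frac14)$, with $\rho=1$ near $0$ and $\tilde\rho=1$ on the support of $\rho$. Put
\[
S_0=\rho(\|\mathcal L\|_{\HS}^2),\qquad U=\tilde\rho(\|\mathcal L\|_{\HS}^2)\,p^{-1}\Theta\circ(QZQ),\qquad Z=(1+\mathcal L)^{-1}Q .
\]
The vector field $U$ moves only those entries of $H$ that carry Gaussian noise. Let $\Pi$ be the spectral projection of $H$ for $I_\alpha^+$, so that $\Pi Q=\Pi$. On the support of $S_0$,
\[
\Pi U\Pi=\Pi(Z+\mathcal LZ)\Pi=\Pi .
\]
There the derivative of $\tr g(H)$ along $U$ is therefore $\tr g'(H)$. In the full case $\mathcal L=0$ and $U=\psi(H)^3$, so the derivative of $g(H)$ along $U$ is $g'(H)$.

Given $\Theta$, write $\Theta\circ B_u=\sqrt{2s}\,\gamma$. Then $\gamma$ is a standard Gaussian vector in the space of symmetric matrices supported on $\Theta$, with the trace inner product. Put $S_{k+1}=(2s)^{-1/2}\nabla^*(S_kU)$. Each $S_k$ is supported in the support of $S_0$, so \eqref{ibp} follows from $k$ integrations by parts.

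We now bound $S_k$. For $|z-x_\alpha|\le C/N$ we have $\|G(z)\|_{\HS}^2\le C\nu_\alpha|\im z|^{-2}$. The $j$th derivative of $G$ in $H$, viewed as a tensor, has Hilbert--Schmidt norm at most $j!\,\|G\|_{\HS}^{j+1}$. By \eqref{HS} with $n=j+1$, and since $N\sqrt s\le1$,
\[
\|\nabla^jQ\|_{\HS}\le C_j(N\sqrt s)^j\nu_\alpha^{(j+1)/2}\le C_j\nu_\alpha^{(j+1)/2}.
\]
Matrix products, and entrywise multiplication by $M$ or $\Theta$, are bounded in Hilbert--Schmidt norm uniformly in $N$. The same is true of the four-linear map that produces $\mathcal L$ from $Q$. Moreover $\|(1+\mathcal L)^{-1}\|\le2$ on the support of $U$. By the Leibniz rule, each derivative of $S_0$ and $U$ has Hilbert--Schmidt norm at most $C(1+\nu_\alpha)^C$. The bound on $S_k$ follows from (T4), H\"older's inequality and induction.

In the masked case, let $v_a$ be the eigenvectors with eigenvalue in the support of $\psi$. Their number is $\prec1$, and their entries are $\prec N^{-1/2}$. The entries of $M$ are bounded, and those above the diagonal are independent and centred, so $\|M\|\prec\sqrt N$. Hence
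\[
\langle v_a,(M\circ v_cv_d^T)v_b\rangle=\langle v_a\circ v_c,M(v_b\circ v_d)\rangle\prec N^{-1/2}.
\]
Thus $\|\mathcal L\|_{\HS}\prec N^{-1/2}$, and $S_0=1$ with very high probability.
\end{proof}

Let $\mathcal G$ be the event that $S_0=1$ for all $\alpha$. By \eqref{prim} and \eqref{ibp} with $k=1$, we obtain the Wegner estimate
\begin{equation}\label{wegner}
\E\big[\mathbf 1_{\mathcal G}\tr h(H)\big]\le Cs^{-1/2}\max_\alpha\|1+\nu_\alpha\|_C^C\,\|h\|_1
\end{equation}
for smooth bulk $h\ge0$. This is an inequality between measures, so it extends to Borel $h\ge0$.

We next show that oscillations below the eigenvalue spacing contribute little. Call a bulk function $g$ an \emph{$L$-wave} if $g=F^{(k)}$ for a smooth bulk function $F$, and
\[
\|F^{(j)}\|_\infty\le C_j(NL)^{j+1-k}\quad(j\ge0),\qquad\|g'\|_2^2\le CNL .
\]
Here $k$ is the number of vanishing moments of $\theta$. The function $\theta_{1/2}-\theta$ is the $k$th derivative of an element of $C_c^\infty$. Consequently,
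\begin{equation}\label{wave}
g*(\theta_{\ell/2}-\theta_\ell)\ \text{ is an $(N\ell)^{-1}$-wave whenever $g$ is a bulk function with $\Hn g\le C$.}
\end{equation}

\begin{lemma}\label{lem:wave}
Fix $c>0$ and $\eps\in(0,\frac12]$, and let $k$ be large enough. Let $N^c\le L\le N^2$ and $1\le L_0\le L$. Suppose that $H=A+\Theta\circ B_\tau$ with $\tau=N^{-1}L_0^{-2+3\eps}$, and that $\max_\alpha\nu_\alpha\prec1$. Then every $L$-wave $g$ satisfies
\[
|\E X_H(g)|\le N^{-2},\qquad\E X_H(g)^2\le L^{-\eps/4}.
\]
\end{lemma}

\begin{proof}
Since $\nu_\alpha\le N$, all moments of $\nu_\alpha$ are $N^{o(1)}$. Let $\E'$ average over the last increment of $B$ of length $u=N^{-1}L^{-2+\eps}\le\tau$. Then $s^{-1/2}=NL^{1-\eps/2}$.

Apply \eqref{ibp} to each of the $O(N)$ pieces $F_\alpha$ of $F$. The complement of $\mathcal G$ is negligible, because all functions involved are polynomially bounded. We get, for every $D$,
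\[
\|\E'\tr g(H)\|_2\le N^{1+o(1)}(NL)^{1-k}(NL^{1-\eps/2})^k+N^{-D}.
\]
This is at most $N^{-3}$ for large $k$. So is $N|\int g\varrho|=N|\int F\varrho^{(k)}|$.

By the Gaussian Poincar\'e inequality, the mean conditional variance of $\tr g(H)$ is at most $2s\,\E\tr g'(H)^2$. We apply \eqref{wegner} with the whole increment $B_\tau$ and bound this by
\[
N^{-2}L^{-2+\eps}\cdot N^{1+o(1)}L_0^{1-3\eps/2}\cdot NL+N^{-D}\le N^{o(1)}L^{-\eps/2}.\qedhere
\]
\end{proof}

\section{Matrices with a Gaussian component}\label{sec:gauss}

\begin{proposition}\label{prop:gauss}
Let $\tau=N^{-a}$ with fixed $0<a\le c_*/6$, and let $H=\sqrt{1-\tau}\,W+V+B_\tau$. Here $W$ is a light-tailed Wigner matrix independent of $B$, and $V$ is deterministic with bounded rank and norm. For smooth bulk $g$,
\begin{align}
\E\tr|g|(H)&\le CN\|g\|_1,\label{g1}\\
\E X_H(g)^2&\le C\sigma(g)^2+C\tau^{-6}\|g\|_1^2 .\label{g2}
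\end{align}
If $V=0$ and $f\in C_c^\infty$, then $X_H(f_\eta)\overset d\to\mathcal N(0,\sigma(f)^2)$.
\end{proposition}

Put $H_t=\sqrt{1-\tau}\,W+V+B_t$ for $0\le t\le\tau$. Lemma \ref{lem:local} applies to all these matrices. In particular \eqref{g1} follows from \eqref{wegner} with $u=1/N$.

For deterministic $A$ put $P_ug(A)=\E\tr g(A+B_u)$. Its gradient is $T_ug(A)=\E g'(A+B_u)$. By orthogonal invariance, $T_ug(A)$ is diagonal in an eigenbasis of $A$, with entries
\begin{equation}\label{Tg}
\int g'p_i=-\int gp_i' .
\end{equation}
The process $M_t=P_{\tau-t}g(H_t)$ is a continuous martingale with $M_\tau=\tr g(H)$. By It\^o's formula,
\begin{equation}\label{bracket}
\langle M\rangle_\tau=\frac2N\int_0^\tau\|T_ug(H_{\tau-u})\|_{\HS}^2\,\dd u .
\end{equation}

\subsection{The main estimate}
\begin{lemma}\label{lem:key}
For $0<u\le\tau$ and smooth bulk $g$,
\[
N^{-1}\E\|T_ug(H_{\tau-u})\|_{\HS}^2\le C\min\{u^{-2}\|g\|_2^2,\|g'\|_2^2\}.
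\]
\end{lemma}

\begin{proof}
The second bound follows from Jensen's inequality and \eqref{g1}. For the first, call $\alpha$ \emph{good} if $u\ge1/N$ and $H_{\tau-u}$ is $\delta_0$-regular at $(x,u)$ for all $x\in I_\alpha$. Otherwise call it \emph{bad}. Split $g=g^{\rm good}+g^{\rm bad}$ accordingly. This splitting depends only on $H_{\tau-u}$.

Let $\lambda_i$ be the eigenvalues of $H_{\tau-u}$. At a regular point $x$ we have $\sum_i((\lambda_i-x)^2+u^2)^{-1}\le2N/u$. By \eqref{Tg}, \eqref{lip} and the Cauchy--Schwarz inequality,
\[
\|T_ug^{\rm good}\|_{\HS}^2\le\frac Cu\sum_i\int\frac{g^{\rm good}(x)^2\,\dd x}{(\lambda_i-x)^2+u^2}\le\frac{CN}{u^2}\|g\|_2^2 .
\]

For the bad part we apply the full case of Lemma \ref{lem:ibp} to the last increment of $B$ of length $u'=\min\{u,1/N\}$. Decompose $g_\alpha=h_1'+h_0$ as in \eqref{prim}. Then
\[
T_ug_\alpha(H_{\tau-u})=\E[Z_\alpha\mid H_{\tau-u}],\qquad Z_\alpha=S_2h_1(H)+S_1h_0(H).
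\]
We have $\|Z_\alpha\|_{\HS}\le C\nu_\alpha^{1/2}\|g_\alpha\|_1(|S_2|+N|S_1|)$. Lemma \ref{lem:local}(ii) and $\|g_\alpha\|_1^2\le2\|g_\alpha\|_2^2/N$ give
\[
\big(\E\|Z_\alpha\|_{\HS}^4\big)^{1/2}\le C(N/u')^2\|g_\alpha\|_1^2\le CNu'^{-2}\|g_\alpha\|_2^2 .
\]
The matrix $Z_\alpha$ is a function of $H$ supported in $I_\alpha^+$, and these intervals have bounded overlap. Hence
\[
\frac1N\E\|T_ug^{\rm bad}\|_{\HS}^2\le\frac CN\sum_\alpha\E\big[\mathbf 1_{\alpha\text{ bad}}\|Z_\alpha\|_{\HS}^2\big]\le\frac C{u'^2}\max_\alpha\P(\alpha\text{ bad})^{1/2}\,\|g\|_2^2 .
\]
This proves the claim for $u\le1/N$. For $u\ge1/N$ we use $\P(\alpha\text{ bad})\le C(Nu)^{-4}$, from Lemma \ref{lem:local}(i).
\end{proof}

\subsection{Proof of \eqref{g2}}
In \eqref{bracket} write $g=(g-g*\theta_u)+g*\theta_u$. Apply the first bound of Lemma \ref{lem:key} to the first summand and the second bound to the other. By Plancherel's theorem and scaling in $u$,
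\[
\E(M_\tau-M_0)^2\le C\int_0^\infty\big(u^{-2}\|g-g*\theta_u\|_2^2+\|g'*\theta_u\|_2^2\big)\dd u\le C\sigma(g)^2 .
\]
It remains to show that
\begin{equation}\label{initial}
\Big\|M_0-N\int g\varrho\Big\|_2\le C\tau^{-3}\|g\|_1 .
\end{equation}
View $P_\tau g$ as a function of the ordered eigenvalues, and consider the convex set
\[
\Omega=\Big\{\lambda_1\le\dots\le\lambda_N:\sum_i|\lambda_i-\sqrt{1-\tau}\,\gamma_i|\le\tau^{-1}\Big\}.
\]
For $\lambda\in\Omega$ and $\im w\ge c\tau$, the Stieltjes transform of $\lambda$ differs from $m(w)$ by $O(N^{-1}\tau^{-3}+\sqrt\tau)$. So every point of $\Omega$ is $\delta_0$-regular at $(x,\tau)$ for all $x\in I$. By \eqref{Tg} and \eqref{lip}, each partial derivative of $P_\tau g$ is $O(\tau^{-2}\|g\|_1)$ on $\Omega$. Thus $P_\tau g$ varies by at most $C\tau^{-3}\|g\|_1$ on $\Omega$.

By (T1) and Lidskii's inequality, the spectrum of $H_0$ lies in $\Omega$ with very high probability. So does that of $\sqrt{1-\tau}\,W'$, where $W'$ is a GOE matrix. By (T5) we have $|P_\tau g|\le N^2\|g\|_1$ everywhere. Therefore $M_0$ is within $C\tau^{-3}\|g\|_1$ in $L^2$ of
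\[
\E P_\tau g(\sqrt{1-\tau}\,W')=\E\tr g(B_1).
\]
Now \eqref{initial} follows from (T3). \qed

\subsection{The Gaussian limit}
By passing to subsequences we may assume that either $\eta\ge\tau^4$ or $\eta\le\tau^4$ for all $N$.

In the first case Lemma \ref{lem:smooth} applies to $g=f_\eta$, with $\mu\to0$ and $\varsigma\to\sigma(f)^2$. The characteristic function $\varphi$ of $X_H(f_\eta)$ satisfies $\varphi'(t)=-t\sigma(f)^2\varphi(t)+o(1)$ locally uniformly, and the claim follows.

In the second case the right side of \eqref{initial} is $O(\tau)$. By the central limit theorem for continuous martingales, it suffices to show that $\langle M\rangle_\tau\to\sigma(f)^2$ in probability. Write
\[
\langle M\rangle_\tau=\int_0^{\tau/\eta}q_N(t)\,\dd t,\qquad q_N(t)=\frac{2\eta}N\|T_{t\eta}f_\eta(H_{\tau-t\eta})\|_{\HS}^2 .
\]
Lemma \ref{lem:key} gives $\E q_N(t)\le C\min\{t^{-2},1\}$. By Jensen's inequality, $q_N(t)$ is at most a conditional expectation of $C\im m_H(E+\ii\eta)$. It is therefore bounded in $L^2$, by Lemma \ref{lem:local}(ii). So it suffices to find the limit in probability of $q_N(t)$ for each fixed $t>0$.

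Let $\lambda_i$ be the eigenvalues of $H_{\tau-t\eta}$ and put $y_i=(\lambda_i-E)/\eta$. We have $Nt\eta\to\infty$. So for every $\delta>0$, with probability tending to one, this matrix is $\delta$-regular at $(x,t\eta)$ for all $x$ in the support of $f_\eta$. By \eqref{poisson}, uniformly in $i$ and in probability,
\[
\eta\int f_\eta'p_i=h_t(y_i)+\frac{o(1)}{1+y_i^2},\qquad h_t(y)=\frac1\pi\int f'(x)\im\frac1{y-x-tm(E)}\,\dd x .
\]
The Stieltjes transform of the measure $(N\eta)^{-1}\sum_i\delta_{y_i}$ converges in probability to the constant $m(E)$, by \eqref{weak}. This measure therefore converges vaguely to $\varrho(E)\,\dd y$, and its integral of $(1+y^2)^{-1}$ stays bounded. As $h_t(y)=O((1+y^2)^{-1})$, we conclude that
\[
q_N(t)\to2\varrho(E)\int h_t^2=2\varrho(E)\int\xi^2|\hat f(\xi)|^2e^{-2\pi\varrho(E)t|\xi|}\,\dd\xi .
\]
The integral of the right side over $t>0$ is $\sigma(f)^2$. This proves Proposition \ref{prop:gauss}. \qed

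\section{Removing the Gaussian component}\label{sec:relax}

\subsection{Truncation}
If $H$ is light-tailed, put $H^0=H$. Otherwise we truncate, as in \cite[Section 6]{HK}. Let $x=\sqrt NH_{ij}$ and $r=4+\eps_0-2\delta_{ij}$, with $\E|x|^r\le C_0$. Put $T=N^{1/2-2\eps_1}$, $q=C_0T^{-r}$ and $a_k=\E x^k\mathbf 1_{|x|>T}$. With probability $1-q$ we replace $x$ by $x\mathbf 1_{|x|\le T}$. With probability $q$ we replace it by an independent variable $\zeta$ with
\[
\E\zeta=(1-q)a_1/q,\qquad\E\zeta^2=\E x^2+(1-q)a_2/q .
\]
Since $a_1^2\le qa_2$ and $a_2\le qT^2$, such a $\zeta$ exists with $|\zeta|\le CT$. For small $\eps_1=\eps_1(\eps_0)>0$ this gives a Wigner matrix $H^0$, with the same $\eps_0$, such that
\[
|H^0_{ij}|\le N^{-\eps_1},\qquad\P(H^0\ne H)\to0 .
\]
It satisfies the hypothesis of (T2), and it satisfies the Doeblin condition if $H$ does.

\subsection{A comparison lemma}
We combine the Lindeberg replacement of \cite{TV} with a self-improving iteration, an idea also used in \cite{KY}. Fix $\eps>0$, let $1\le L\le N^{1/2}$, and put $\delta=N^{-\eps}/L$. Let $\mathcal V_r$ be the set of symmetric matrices with at most $2r$ nonzero entries, each of modulus at most $r\delta$.

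\begin{lemma}\label{lem:compare}
Let $H^0,H^1$ be Wigner matrices satisfying the hypothesis of (T2), whose entries are at most $\delta$ in modulus with very high probability. Suppose that for all $n\ge1$,
\begin{equation}\label{match}
\big|\E(H^0_{ij}/\delta)^n-\E(H^1_{ij}/\delta)^n\big|\le C_nN^{-\eps-2+\delta_{ij}} .
\end{equation}
Let $g$ be a bulk function of size $A\in[1,N^3]$ at a scale $\ell\in[(NL)^{-1},1]$. Let $\Phi(H)$ be $X_H(g)$ or $X_H(g)^2$, or, if $A=1$, $e^{\ii tX_H(g)}$. Then for every $D$ there is $R$ such that
\[
|\E\Phi(H^0)-\E\Phi(H^1)|\le CN^{-\eps}\sup_{V\in\mathcal V_R}|\E\Phi(H^1+V)|+CN^{-D}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_*$ be the supremum of $\Gamma(z)$ over $\re z\in I$ and $\ell\le\im z\le2\ell$. The $K$th derivative in a matrix entry satisfies $|\partial^K\tr G|\le C_K\Gamma^K/|\im z|$. By \eqref{HS} with $n=K+1$ and the monotonicity of $y\Gamma$, we get $|\partial^KX_H(g)|\le C_KA\Gamma_*^K$. Hence
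\[
|\partial^K\Phi|\le C_KN^8\Gamma_*^K\qquad(K\ge0).
\]
Take $H^0$ and $H^1$ independent, and pass from one to the other one entry at a time, through matrices $H^{[\beta]}$. We always have $\Gamma_*\le N^2$. By (T2) and a resolvent expansion, with very high probability $\Gamma_*\le N^{\eps/2}L$ for all the matrices $H^{[\beta]}+V$ with $V\in\mathcal V_r$, for any fixed $r$. Put
\[
\Xi_r=\max_\beta\sup_{V\in\mathcal V_r}|\E\Phi(H^{[\beta]}+V)| .
\]

Fix $V\in\mathcal V_r$ and a step at which the entry $h$ at position $(i,j)$ is replaced by $h'$. Let $\varphi(v)$ be the expectation of $\Phi(H^{[\beta]}+V)$ when this entry of $H^{[\beta]}$ is set equal to $v$. Let $P$ be the Taylor polynomial of $\varphi$ of degree $K-1$ at $0$. On $|v|\le2\delta$ we have $|\varphi-P|\le C_KN^{8-K\eps/2}$. Take $K$ large. Since $|h|\le\delta$ with very high probability,
\[
\E\varphi(h+v)=\E P(h+v)+O(N^{-D-2})\qquad(|v|\le\delta),
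\]
and likewise for $h'$. The left side is bounded by $\Xi_{r+1}$.

Consider polynomials of degree less than $K$ in the variable $v/\delta$. On them the map $P\mapsto\E P(h+\cdot)$ is triangular, with unit diagonal and bounded entries. All norms on this space are equivalent, so the coefficients of $P$ in $v/\delta$ are $O(\Xi_{r+1}+N^{-D-2})$. By \eqref{match},
\[
|\E\varphi(h)-\E\varphi(h')|\le CN^{-\eps-2+\delta_{ij}}\,\Xi_{r+1}+CN^{-D-2}.
\]
Summing over the steps, we get for all $\beta$ and $V\in\mathcal V_r$
\begin{equation}\label{iter}
|\E\Phi(H^{[\beta]}+V)-\E\Phi(H^1+V)|\le CN^{-\eps}\,\Xi_{r+1}+CN^{-D}.
\end{equation}
Thus $\Xi_r\le\sup_{\mathcal V_r}|\E\Phi(H^1+V)|+CN^{-\eps}\Xi_{r+1}+CN^{-D}$. We iterate this from $r=1$ up to $R>1+(D+8)/\eps$, use $\Xi_R\le CN^8$, and insert the result in \eqref{iter} with $r=0$.
\end{proof}

\subsection{Frequencies up to $N^{1+c}$}
\begin{proposition}\label{prop:low}
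There is $c_0=c_0(\eps_0)>0$, equal to $1/2$ for light-tailed $H$, such that the following hold for $\ell=N^{-1-c}$ with fixed $c\in(0,c_0)$.
\begin{itemize}
\item[(i)] $\E X_{H^0}(g*\theta_\ell)^2\le C\Hn g^2$ for all bulk $g$.
\item[(ii)] $\E\#\{i:|\lambda_i(H^0)-x|\le\ell\}\le CN\ell$ for all $x\in I$.
\item[(iii)] $X_{H^0}(f_\eta)\overset d\to\mathcal N(0,\sigma(f)^2)$ for all $f\in C_c^\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a matching matrix.} Put $a_0=\min\{\eps_0/2,\eps_1,c_*/6\}$, let $0<a\le a_0$, and put $\tau=N^{-a}$. For any real $b_3$ and $b_4\ge b_3^2+1$ there is a law with first four moments $0,1,b_3,b_4$, supported on $0$ and the roots of $x^2-b_3x-(b_4-b_3^2)$. Let $m_3,m_4$ be the third and fourth moments of $\sqrt NH^0_{ij}$, where $i\ne j$. Give $\sqrt NW_{ij}$ the law with
\[
b_3=(1-\tau)^{-3/2}m_3,\qquad b_4=m_4+b_3^2-m_3^2 .
\]
Let $W_{ii}$ be centred Gaussian with the variance of $H^0_{ii}$, and put $H^1(a)=\sqrt{1-\tau}\,W+B_\tau$. This is a light-tailed Wigner matrix.

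Off the diagonal, the first three moments of $H^0$ and $H^1(a)$ agree, and the fourth moments differ by $O(\tau N^{-2})$. On the diagonal, the variances differ by $O(\tau/N)$. Take $\eps=a/20$ and $L=N^{\eps}$, so that $\delta=\tau^{1/10}$. The remaining moments of $H^0_{ij}/\delta$ and $H^1_{ij}(a)/\delta$ are $O(\delta^{-5}N^{-2+\delta_{ij}-\eps_0/2})$. Hence \eqref{match} holds.

\emph{Step 2: small $c$.} Put $a=a_0/400$, $\tau=N^{-a}$ and $c_1=a/20$. Let $N^{-1-c_1}\le\ell\le N^{-1}$. Claim (iii) follows from Proposition \ref{prop:gauss} and Lemma \ref{lem:compare}, applied to $H^1(a)$ and the characteristic function. Claim (ii) follows in the same way from \eqref{g1}, with $\Phi=X_H(b)$ for a bump function $b$ at scale $\ell$.

For (i), let $\Hn g=1$ and write $g*\theta_\ell=g_1+g_2$, where $g_1=g*\theta_\ell*\theta_{\tau^6}$. Both functions have size $1/\ell$ at scale $\ell$. We have $\sigma(g_2)\le C$ and $\|g_2\|_1^2\le C\|g_2\|_2^2\le C\tau^6$. So \eqref{g2} gives $\E X_{H^1(a)+V}(g_2)^2\le C$ uniformly in $V\in\mathcal V_R$, and Lemma \ref{lem:compare} gives $\E X_{H^0}(g_2)^2\le C$.

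For $g_1$ we compare with $H^1(a_0)$ instead. Lemma \ref{lem:smooth} gives $\E X_{H^1(a_0)}(g_1)^2\le C$. Adding $V\in\mathcal V_R$ changes $X(g_1)$ by at most $C\|g_1'\|_\infty\le C\tau^{-9}$. Therefore
\[
\E X_{H^0}(g_1)^2\le C+CN^{-a_0/20}\tau^{-18}\le C .
\]
This proves the proposition with $c_0=c_1$.

\emph{Step 3: light tails.} Let $H^0=H$ and $c_1\le c<1/2$, and put $\eps=(1/2-c)/6$. For $N^{c_1/2}\le L\le N^c$ put
\[
\tau_1=N^{-1}L^{-2+3\eps},\qquad H^1=\sqrt{1-\tau_1}\,H+B_{\tau_1},\qquad\delta=N^{-\eps}/L .
\]
The $n$th moments of the entries of $H$ and $H^1$ differ by $O(\tau_1N^{-n/2})$. They agree for $n=1$, and off the diagonal also for $n=2$. We have
\[
\tau_1N^{-3/2}\delta^{-3}=N^{-5/2+3\eps}L^{1+3\eps}\le N^{-2-\eps},\qquad\tau_1N^{-1}\delta^{-2}\le N^{-1-\eps},
\]
so \eqref{match} holds. The full case of Lemma \ref{lem:wave}, with $L_0=L$, applies to $H^1+V$. An $L$-wave $g$ has size $(NL)^2$ at scale $(NL)^{-1}$. Hence Lemma \ref{lem:compare} gives
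\begin{equation}\label{waveH}
|\E X_H(g)|\le CN^{-2},\qquad\E X_H(g)^2\le CL^{-\eps/4}.
\end{equation}

Let $\ell'$ be the largest number of the form $2^j\ell$ with $\ell'\le N^{-1-c_1/2}$. Step 2 applies at scale $\ell'$. By \eqref{wave}, $g*\theta_\ell-g*\theta_{\ell'}$ is a sum of $O(\log N)$ waves, so \eqref{waveH} proves (i).

For (ii), let $b\ge\mathbf 1_{[x-\ell,x+\ell]}$ be a bump function at scale $\ell$, so that $\Hn b\le C$. The function $b-b*\theta_\ell$ has vanishing moments up to order $k$, and is therefore a wave. So $b-b*\theta_{\ell'}$ is a sum of $O(\log N)$ waves, and \eqref{waveH} gives $\E X_H(b-b*\theta_{\ell'})=O(N^{-1})$. Finally, $b*\theta_{\ell'}$ is bounded by $C\ell/\ell'$ and supported in an interval of length $C\ell'$. Step 2 gives $\E X_H(b*\theta_{\ell'})=O(N\ell)$, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
We may replace $H$ by $H^0$. Let $\ell$ be as in Proposition \ref{prop:low}. For a continuous bulk function $g$ we have
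\[
|g-g*\theta_\ell|(y)\le C\osc_\ell g(y)\le\frac C\ell\int_{|x-y|\le\ell}\osc_{2\ell}g(x)\,\dd x .
\]
Part (ii) of the proposition then gives $\E|X_{H^0}(g-g*\theta_\ell)|\le CN\int\osc_{2\ell}g$. If $f$ satisfies \eqref{osc} and $g=\chi f_\eta$, this yields
\begin{equation}\label{rem}
\E|X_{H^0}(g-g*\theta_\ell)|\le CN(\eta^{1-\alpha}\ell^\alpha+\ell)\le CN\ell^\alpha .
\end{equation}
For $f\in C_c^\infty$ we may take $\alpha=1$, so part (iii) gives
\begin{equation}\label{moll}
X_{H^0}\big((\chi f_\eta)*\theta_\ell\big)\overset d\longrightarrow\mathcal N(0,\sigma(f)^2).
\end{equation}
Now $\Hn{\chi f_\eta}\le C\Hn f$, and $C_c^\infty$ is dense in $H^{1/2}$. By part (i), \eqref{moll} extends to every $f\in H^{1/2}$.

Put $\alpha_0=1/(1+c_0)$. If $\alpha>\alpha_0$, we can choose $c<c_0$ such that the right side of \eqref{rem} tends to zero. This proves the theorem. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:var}}
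We use a splitting of the law that is standard in Malliavin calculus; see \cite{BC}. For $i<j$, let $J$ be the interval in the Doeblin condition for $\sqrt NH^0_{ij}$. Let $\pi_J$ be the law of the sum of a uniform variable on the middle half of $J$ and an independent $\mathcal N(0,1/N)$ variable. Its density is bounded, and its mass outside $J$ is $O(e^{-cN})$. For a fixed small $p>0$, the law of $\sqrt NH^0_{ij}$ thus dominates $p\,\pi_J(\cdot\mid J)$. Replacing this component by $p\,\pi_J$, we can couple $H^0$ with a matrix
\[
\tilde H=A+\Theta\circ B_{1/N}
\]
so that $\tilde H=H^0$ with very high probability. This matrix falls under the masked case of Section \ref{sec:ibp}.

Let $g$ be a Borel bulk function with $\Hn g\le1$. Let $\ell$ be as in Proposition \ref{prop:low}, put $\ell_j=2^{-j}\ell$, and choose $n$ with $N^{-3}\le\ell_n<2N^{-3}$. Write
\[
g-g*\theta_\ell=\sum_{j<n}g*(\theta_{\ell_{j+1}}-\theta_{\ell_j})+h,\qquad h=g-g*\theta_{\ell_n}.
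\]
By \eqref{wave} and Lemma \ref{lem:wave} with $L_0=1$ and $\eps=1/2$, the sum contributes at most $\sum_j(2^jN^c)^{-1/16}=o(1)$ to the $L^2$ norm of $X_{\tilde H}$. Next, $\|h\|_2^2\le C\ell_n$ and $(\tr h)^2\le N\tr h^2$. So \eqref{wegner} gives
\[
\E[\mathbf 1_{\mathcal G}X_{\tilde H}(h)^2]\le N^{2+o(1)}\ell_n=o(1).
\]
Hence there is an event $\mathcal G'$ of very high probability such that, uniformly in $g$,
\begin{equation}\label{high}
\E\big[\mathbf 1_{\mathcal G'}X_{H^0}(g-g*\theta_\ell)^2\big]=o(1).
\end{equation}
Together with \eqref{moll}, this proves Theorem \ref{thm:main}.

Under the assumptions of Theorem \ref{thm:var} we have $H^0=H$. By (T5) and the embedding $H^{1/2}\subset L^4$,
\[
\E X_H(g-g*\theta_\ell)^4\le CN^{9/2}.
\]
So the indicator in \eqref{high} can be removed by the Cauchy--Schwarz inequality. Proposition \ref{prop:low}(i) completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:counter}}
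Let $H'$ be an independent copy of $H$, and put $D_N(f)=\tr f_\eta(H)-\tr f_\eta(H')$. Let $\mathcal B$ be the Banach space of continuous $f\in H^{1/2}$ supported in $[-1,1]$, with norm $\|f\|_\infty+\Hn f$. If the proposition fails, then $D_N(f)$ is tight for every $f\in\mathcal B$. The closed sets
\[
\{f\in\mathcal B:\ \sup_N\P(|D_N(f)|>K)\le1/8\},\qquad K\in\mathbb N,
\]
then cover $\mathcal B$. By Baire's theorem and linearity, there is $K$ such that
\begin{equation}\label{baire}
\P(|D_N(f)|>K)\le1/4\qquad\text{for all $N$ and all $f$ with $\|f\|_{\mathcal B}\le2$.}
\end{equation}

Let $\Sigma_N$ be the finite set of possible values of $(\lambda_i-E)/\eta$ in $(-1,1)$. Points have zero $H^{1/2}$ capacity: for a smooth bump $0\le b\le1$ with $b(0)=1$, the function $n^{-1}\sum_{j=n}^{2n-1}b(2^jx)$ equals $1$ at $0$, has shrinking support, and has $H^{1/2}$ norm $O(n^{-1/2})$. So any choice of signs on $\Sigma_N$ is attained by some $f$ with $\|f\|_{\mathcal B}\le2$. For this $f$,
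\[
D_N(f)=\sum_{x\in\Sigma_N}\pm(n_x-n_x'),
\]
where $n_x$ and $n_x'$ are the multiplicities of $E+\eta x$ as an eigenvalue of $H$ and $H'$.

Fix $k$ disjoint open subintervals of $(-1,1)$. By Proposition \ref{prop:low}(iii), with probability tending to one each of them contains a rescaled eigenvalue of $H$. Pick the smallest one in each. By Proposition \ref{prop:low}(ii) and independence, with probability tending to one none of these is a rescaled eigenvalue of $H'$. So at least $k$ of the integers $n_x-n_x'$ are nonzero.

For uniformly random signs, the Littlewood--Offord inequality gives $\P(|D_N(f)|\le K)\le CKk^{-1/2}+o(1)$. Some deterministic choice of signs obeys the same bound. For large $k$ and $N$ this contradicts \eqref{baire}. \qed

\end{document}
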